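\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coroll}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\title{The relaxation time of a hard-sphere gas thermalized by its wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider hard spheres of diameter $1$ in a convex vessel of size $L$, in dimension $n\in\{2,3\}$. Their motion is Newtonian. The only source of randomness is the wall, which absorbs, reflects and emits spheres according to the usual laws of kinetic theory. At any fixed small density, we prove that the gas forgets a typical initial microstate, specified with polynomially many digits, within a time $\exp(C\ln^3L)$. The convergence holds in total variation for the law of the whole system. The time is polynomial in $L$ when the density is at most a negative power of $L$, which includes the Boltzmann--Grad scaling. The proof uses no kinetic equation. It combines a unique continuation estimate from the wall with Galilean invariance and a counting argument.
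\end{abstract}

\section*{Introduction}

\paragraph{Model.} Let $n\in\{2,3\}$, let $D\subset(-1,1)^n$ be a convex $C^2$ domain and let $\Lambda=LD$, with inward unit normal $n_x$ and surface measure $d\zeta$. A sphere is a point $z=(x,v)\in\Lambda\times\RR^n$. A configuration $X$ is a finite set of spheres whose centres are at mutual distances at least $1$. The spheres move freely and collide elastically.

Let $M(v)=(2\pi)^{-n/2}e^{-|v|^2/2}$. The wall is described by an activity $\rho>0$ and two measurable functions $\alpha:\partial\Lambda\to[0,1]$ and $\chi:\partial\Lambda\to[c_0,1]$, where $c_0>0$ is fixed.
\begin{itemize}
\item A sphere whose centre reaches $x\in\partial\Lambda$ is absorbed with probability $\chi(x)$. Otherwise it follows Maxwell's law: with probability $\alpha(x)$ it receives a new velocity of density $\sqrt{2\pi}M(v)(v\cdot n_x)_+$, and with probability $1-\alpha(x)$ it is reflected specularly.
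\item Spheres are emitted with Poisson intensity $\chi(x)\rho M(v)(v\cdot n_x)_+\,dv\,d\zeta(x)\,dt$. An emission that would create an overlap is cancelled.
\end{itemize}
This defines a Markov process $(X_t)_{t\ge0}$, with semigroup $(P_t)_{t\geq0}$. Its equilibrium is the Gibbs measure $\mu$, the law of a Poisson process of intensity $\rho M(v)\,dx\,dv$ on $\Lambda\times\RR^n$ conditioned to have no overlap. For small $\rho$ the mean number of spheres is of order $\rho L^n$.

\paragraph{Physical motivations.} This wall is the particle version of the evaporation and condensation condition of rarefied gas dynamics \cite{Sone}. The case $\chi\equiv1$ is the in-flow condition. A vapour in contact with such a wall is expected to reach equilibrium in a time that grows like a power of $L$. A direct Doeblin argument waits for an exceptional event, such as the emptying of the vessel, whose probability is exponentially small in the number of spheres. The resulting times are comparable to recurrence times and say little about a real gas.

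\paragraph{Link with the collisionless gas.} If the collisions are removed, the spheres are independent and the problem reduces to the free-transport equation. With Maxwell's boundary condition, polynomial rates in $L^1$ were proved in symmetric vessels by Aoki and Golse \cite{AG} and by Kuo, Liu and Tsai \cite{KLT}. General vessels were treated by Bernou \cite{Bernou}, who also considers absorbing walls, and by Bernou and Fournier \cite{BF}. The starting point of the present paper is \cite{Bernou}, which stresses the need for constants of physically meaningful size. For the gas with collisions, we ask the following.
\begin{enumerate}[i)]
\item How long does the wall take to erase the memory of the initial state, in the $L^1$ sense for the whole system, when $L\to\infty$ at fixed density?
\item Can the Gibbs state be prepared from the empty vessel in a comparable time?
\end{enumerate}

\paragraph{Known results.} For the Boltzmann equation, rates of convergence are known near equilibrium \cite{Guo} or under a priori bounds \cite{DV}. The link between this equation and hard spheres is due to Lanford \cite{Lanford} for short times, to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS} for equilibrium correlations, and to Deng, Hani and Ma \cite{DHM} on the lifespan of a regular solution. These results concern a vanishing density and do not control the law of the whole system.

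Mechanical systems with stochastic boundaries have been studied at fixed size by Goldstein, Lebowitz and Presutti \cite{GLP}; see also \cite{GKI,GLR,Yarmola}. The ergodic theory of isolated hard spheres \cite{Simanyi} also concerns a fixed number of spheres. An explicit dependence on the size is available for harmonic and weakly anharmonic chains \cite{Menegaki,Lu}. For the gas above at fixed density, we know of no earlier bound on the relaxation time in total variation that is subexponential in the volume.

\paragraph{Hypothesis and main result.} We assume that
\begin{equation}\label{hyp}
L^{-n}\le\rho\le\rho_0,\qquad\text{and we set}\qquad q=1+\frac{\ln L}{\ln(1/\rho)},
\end{equation}
where $\rho_0>0$ is a small absolute constant. The time scale in our results is $L^{Cq^2}$. It is at most $\exp(C'\ln^3L)$ at fixed density. It is a power of $L$ if $\rho\le L^{-c}$ for some fixed $c>0$. The Boltzmann--Grad scaling corresponds to $\rho$ of order $1/L$.

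We write $\|\cdot\|$ for the total variation distance, defined as a supremum over events, and $\Ent$ for the relative entropy. A \emph{decomposition} of $\mu$ is a representation $\mu=\int\mu^\theta\,\pi(d\theta)$ as a mixture of probability measures, indexed by a standard probability space. Its \emph{information} is
\[H=\int\Ent(\mu^\theta\,|\,\mu)\,\pi(d\theta).\]
One may think of $\theta$ as the result of a measurement of $X_0$, and of $\mu^\theta$ as the law of $X_0$ given this result. If $\theta$ is discrete, $H$ is at most its Shannon entropy.

In the three statements below, $A\ge1$ is arbitrary, $C$ and $L_0$ depend only on $A$, $D$ and $c_0$, and we assume (\ref{hyp}) and $L\ge L_0$.

\begin{thm}\label{main}
For every decomposition of $\mu$ with finite information $H$, and all $t\ge(1+H)L^{Cq^2}$,
\[\int\|\mu^\theta P_t-\mu\|\,\pi(d\theta)\le L^{-A}.\]
\end{thm}

For $\gamma\in(0,1]$, let $Z_\gamma(X)$ record the number of spheres of $X$ in each cell of the grid $\gamma\ZZ^{2n}$. It specifies all positions and velocities with precision $\gamma$.

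\begin{coroll}\label{cor}
Let $t\ge L^{Cq^2}$.
\begin{enumerate}[(1)]
\item Every probability measure $\mu'\le L^A\mu$ satisfies $\|\mu'P_t-\mu\|\le L^{-A}$.
\item In equilibrium, $|\mathrm{Cov}(\varphi(X_0),\psi(X_t))|\le L^{-A}$ for all measurable $\varphi,\psi$ with values in $[0,1]$.
\item Suppose that $t\ge L^{Cq^2}\ln(e/\gamma)$. Outside a set of values of $Z_\gamma(X_0)$ of probability at most $L^{-A}$, the law of $X_t$ given $Z_\gamma(X_0)$ is within $L^{-A}$ of $\mu$.
\end{enumerate}
\end{coroll}

Question ii) has a positive answer if the activity of the wall is raised gradually.

\begin{thm}\label{fill}
There is a deterministic, non-decreasing, piecewise constant schedule of activities going from $L^{-n}$ to $\rho$, of total duration at most $L^{Cq^2}$, that brings the empty vessel within $L^{-A}$ of $\mu$.
\end{thm}

\begin{rmk}
No regularity is required of the initial laws or of the observables, and they may involve all the spheres. In (3), for small $\gamma$, each initial law is concentrated on a set of exponentially small Gibbs measure.
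\end{rmk}

\begin{rmk}[Limitations]
At fixed density our bound is quasi-polynomial, whereas a polynomial one is expected. Theorem \ref{main} concerns most members of a decomposition, so it does not cover a prescribed macroscopic perturbation such as a sudden change of temperature. The condition $c_0>0$ is used in an essential way, and closed vessels are not treated.
\end{rmk}

\paragraph{Proof strategy.} If the gas keeps some memory for a long time, an entropy argument produces a non-trivial function $F(t,X)\in\{0,1\}$ that rarely changes along the process. We show in three stages that no such function exists.

First, $F$ hardly depends on the spheres within a distance of order $q$ from the wall. To remove such a sphere without changing $F$, we steer it towards the wall through collisions with auxiliary spheres, which are themselves removed by induction.

Next, the Gibbs measure does not feel the wall beyond that distance. Hence $F$ defines a local observable that is almost conserved by the isolated gas in a much larger periodic box. By Galilean invariance, so are copies of this observable that travel at small velocities.

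Finally, these copies are all determined by the same region at time $0$, but they end in disjoint regions. Since that initial region has few degrees of freedom, a linear algebra argument shows that the observable depends only on polynomially many digits of the configuration. These digits must then determine a much larger number of independent bits, which forces the bits to be almost constant.

Mixing by escape of information goes back to the ideal gas \cite{VS}. The comparison of frames with different velocities recalls Mautner's lemma and the ergodicity along almost every ray of Ampelogiannis and Doyon \cite{AD}. The construction of $F$ uses correlated sampling \cite{Broder,AS}.

\paragraph{Plan of the paper.} Section \ref{S1} collects the basic properties of the model and states the key estimate, Proposition \ref{key}. Sections \ref{S2}, \ref{S3} and \ref{S4} carry out the three stages above. The main results are deduced in Section \ref{S5}.

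\section{Setting and first properties}\label{S1}

\subsection{Notations and time reversal}

Throughout, $L$ is large, and the constants $C$ do not depend on $L$, $\rho$, $\alpha$ or $\chi$. We write $X\pm z$ for the addition or removal of a sphere, $X\cap O$ for the spheres centred in $O$, and $X\oplus u$ for the configuration in which $u$ is added to every velocity. Closed balls are denoted by $\BB(x,r)$, and $b_n$ is the volume of the unit ball of $\RR^n$. The cube $U=[-L,L]^n$ contains $\Lambda$ and holds at most $CL^n$ spheres. The signed distance $d(x)$ to $\partial\Lambda$, positive inside, is concave. We set $\Lambda_r=\{d>r\}$.

Between two events at the wall, the process follows the hard-sphere flow, which is defined almost everywhere and preserves the Liouville measure \cite{Alexander}. The emission rate is at most $CL^{n-1}$, and the number of visits of a given sphere to the wall is dominated by a geometric variable. The process is therefore defined at all times for absolutely continuous initial laws.

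\begin{lemma}\label{rev}
The process started from $\mu$ is stationary, and its law is invariant under the reversal of time and velocities.
\end{lemma}

\begin{proof}
Parametrize a trajectory on $[0,t]$ by its initial state, its emissions, the type of each encounter with the wall, and the velocities drawn at diffuse reflections. Use as reference the Liouville measure for the initial state, $|v\cdot n_x|\,dv\,d\zeta\,dt$ for each emission and $|v\cdot n_x|\,dv$ for each diffuse reflection. The flow preserves volumes, hence fluxes, so this reference measure is invariant under reversal.

Up to a constant, the density of the trajectory is the product of $\rho M(v)$ for each initial sphere, $\chi\rho M(v)$ for each emission, $\chi$ for each absorption, $(1-\chi)\alpha\sqrt{2\pi}M(v)$ or $(1-\chi)(1-\alpha)$ for each reflection, and $\exp(-\int_0^t\lambda(X_s)ds)$. Here $\lambda$ is the rate of accepted emissions, which depends only on the positions. By the balance of particle number and energy, this product is unchanged under reversal. In particular $X_t$ has law $\mu$.
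\end{proof}

\subsection{The Gibbs measure}

The following facts hold for the Gibbs measure of activity $\rho$ in any bounded measurable subset of $\RR^n$ or of a torus. Directly from the definition, for $\varphi\ge0$,
\begin{equation}\label{gnz}
\EE\sum_{z\in X}\varphi(X-z,z)=\rho\int\EE\big[\varphi(X,z)\mathbf 1_{\{X+z\text{ has no overlap}\}}\big]M(v)\,dz.
\end{equation}
In particular, the expected number of tuples of distinct spheres with a given property is at most its value for the Poisson process.

Given the positions, the velocities are independent Gaussian variables. So the law of $(X\oplus u)\cap U$ has a density with respect to that of $X\cap U$ whose second moment is at most $\exp(CL^n|u|^2)$. For $|u|\le L^{-n/2}$ and any event $E$ depending on the spheres in $U$, we obtain
\begin{equation}\label{boost}
\PP(X\oplus u\in E)\le C\,\PP(X\in E)^{1/2},\qquad|\PP(X\oplus u\in E)-\PP(X\in E)|\le CL^{n/2}|u|.
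\end{equation}

We take $\rho_0$ so small that $b_n\rho\le\sqrt\rho\le1/2$. The next lemma is classical, see \cite{KL,HPP}; we recall the argument.

\begin{lemma}\label{static}
\begin{enumerate}[(1)]
\item For bounded $\varphi$, $\Var\varphi\le2\,\EE\sum_{z\in X}(\varphi(X)-\varphi(X-z))^2$.
\item If two regions contain the $j$-neighbourhood of a set $O$, with $j$ an integer, then the two laws of $X\cap O$ are within $|O|\rho^{j/2}$ of each other.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the chain in which spheres die at rate $1$ and are born with intensity $\rho M(v)dz$ when there is room. It is reversible, and its Dirichlet form is $\EE\sum_z(\varphi(X)-\varphi(X-z))^2$. Couple two such chains through the same births and deaths. A discrepancy dies at rate $1$. In the common region, a new one can appear only within distance $1$ of an old one.

For (1), the expected number of discrepancies decays at rate $1-b_n\rho\ge1/2$. Hence every bounded function converges uniformly to its mean at that rate, and the spectral gap is at least $1/2$.

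For (2), take the coupled chain in its stationary state. The density $w(x)$ of discrepancies is at most $2\rho\le1$, and satisfies $w(x)\le\rho\int_{\BB(x,1)}w$ in the common region. Iterating $j$ times gives $w\le(b_n\rho)^j$ on $O$.
\end{proof}

\subsection{Almost conserved observables}

We add to the system a clock $t$ running on a circle $\RR/t_0\ZZ$, equipped with the uniform probability $dt$. No estimate will depend on $t_0$. A \emph{state} is a pair $S=(t,X)$, distributed according to $dt\otimes\mu$. An \emph{observable} is a measurable function $F(t,X)\in\{0,1\}$. For the stationary process, with $t$ uniform and independent of it, we set
\[\delta_s(F)=\PP\big(F(t+s,X_s)\ne F(t,X_0)\big),\qquad\delta(F)=\sup_{0\le s\le1}\delta_s(F).\]

\begin{prop}\label{key}
For every $A\ge1$ there is $C$ such that, for $L$ large, $\delta(F)\le L^{-Cq^2}$ implies
\[\int\Var_\mu F(t,\cdot)\,dt\le L^{-A}.\]
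\end{prop}

\section{Unique continuation from the wall}\label{S2}

Fix $B\ge n$, on which the constants of this section may depend, and set
\begin{equation}\label{defr}
r=10+\Big\lceil\frac{2B\ln L}{\ln(1/\rho)}\Big\rceil,\qquad\text{so that}\qquad\rho^{(r-10)/2}\le L^{-B},\quad r\le Cq\le C\ln L.
\end{equation}

\begin{prop}\label{erase}
For every observable $F$, there is an observable $G$ depending only on $t$ and $X\cap\Lambda_r$ such that
\[\PP(F\ne G)\le L^{Cr^2}\delta(F)+CL^{2n-B}.\]
\end{prop}

\subsection{Spheres that can slide out of the vessel}

Write $\delta=\delta(F)$. Fix $x_*\in\partial\Lambda$, with normal $n_*$, and a unit vector $\ee$ such that $\ee\cdot n_*=-1/20$. This oblique direction will leave room for auxiliary spheres next to the wall. On $\BB(x_*,L^{1/3})$ we have $\nabla d=n_*+O(L^{-2/3})$. Set $k_0=200r$ and, for $0\le k\le k_0$,
\[V_k=\sqrt{4B\ln L}+3(k_0-k),\qquad V_*=5V_0,\qquad g_k=L^{-B}V_*^{-5(k_0-k)}.\]
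Note that $V_*\to\infty$ and $V_*\le C\ln L$. The letter $\Gamma$ denotes any quantity bounded by $L^{Cr}$, with $C$ independent of $k$. Fixed powers of $1/\rho$, $1/g_k$ and $e^{V_*^2}$ are of this form.

We will use states with up to two additional marked spheres, of speeds at most $V_*$ and creating no overlap. They are measured by $\mm$, the product of $dt\otimes\mu$ and of the Lebesgue measure for each marked sphere. By (\ref{gnz}), forgetting marks sends $\mm$ to a measure bounded by $\Gamma\mm$.

For such a state $\Sigma$, let $\Sigma^s$ be its image by free flight during a time $s$. Let $\Phi_s\Sigma$ be its image by the hard-sphere flow when the wall only absorbs. In both cases the clock advances by $s$. For each $s$ with $|s|\le L^{-n}$,
\begin{equation}\label{flow}
\mm\big\{\Sigma:\text{at most one sphere is absorbed between }0\text{ and }s,\ F(\Phi_s\Sigma)\ne F(\Sigma)\big\}\le\Gamma\delta.
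\end{equation}
Indeed, from such a state the process follows $\Phi_s$ with probability at least $c_0/2$. For $s<0$ we use Lemma \ref{rev}.

A configuration is \emph{$(g,V)$-loose} if its centres are at mutual distances at least $1+g$ and at distance at least $g$ from the wall, and if its speeds are at most $V$. For $1\le k\le k_0$, let $\cA_k$ be the set of pairs $(S,z)$, with $S=(t,X)$ and $z=(x,v)$, such that:
\begin{enumerate}[(a)]
\item $X+z$ is $(g_k,V_k)$-loose;
\item $d(x)\le(k+3)/40$ and $|x-x_*|\le L^{1/3}-4k$;
\item the distance from $x+s\ee$ to the centres of $X$ is at least $1+g_k$ for $0\le s\le4k$, and at least $\frac54+g_k$ for $1\le s\le4k$.
\end{enumerate}
Set $\epsilon_0=\delta$ and $\epsilon_k=\delta+\mm\{(S,z)\in\cA_k:F(S+z)\ne F(S)\}$.

\begin{lemma}\label{slide}
We have $\epsilon_k\le\Gamma\epsilon_{k-1}$ for $1\le k\le k_0$. Hence $\epsilon_{k_0}\le L^{Cr^2}\delta$.
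\end{lemma}

\begin{proof}
Call a set \emph{negligible} if its measure is at most $\Gamma\epsilon_{k-1}$. Put
\[g=g_k,\qquad\ell=gV_*^{-2},\qquad h=gV_*^{-4},\qquad a=g^4,\qquad\tau=a/V_*.\]

\textbf{Step 1.} We choose a path along which $z$ will be moved. If $k\ge2$, the pairs with $d(x)\le(k+2)/40$ already belong to $\cA_{k-1}$, and we discard them. Cover the remaining values of $z$ by $\Gamma$ balls of radius $a$ centred at such values. It suffices to treat one ball $\BB(z^0,a)$, with $z^0=(x^0,v^0)$. Let $\cS$ be the set of states $S$ such that $(S,z)\in\cA_k$ for some $z$ in this ball. We define a path in $\RR^{2n}$ starting from $z^0$, and we attach to each of its points $\bar z=(\bar x,\bar v)$ a unit vector $\bar\omega$ and a vector $\bar\xi\perp\bar\omega$.

If $k\ge2$, the position goes from $x^0$ to $x^0+\frac35\ee$ and the velocity does not change. We take $\bar\omega=\ee$ and $\bar\xi=0$. Since $d$ decreases at rate $\frac1{20}+o(1)$ along $\ee$ and $d(x^0)\ge\frac1{10}$,
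\begin{equation}\label{depth}
\frac1{100}\le d(\bar x+\bar\omega)\le\frac{k+2}{40}-\frac1{100}.
\end{equation}

If $k=1$, the position moves along $\ee$ until $d=\ell$, which takes a length less than $3$. The velocity then goes along a segment to $-n_*$. We have $\ell\le d(\bar x)\le\frac1{10}$. When the unit vector $\omega$ varies with $|\omega-\ee|\le\frac15$, the product $\omega\cdot n_*$ covers $[-0.24,0.14]$. We can therefore choose $\bar\omega$ with
\[|\bar\omega-\ee|\le\tfrac15,\qquad d(\bar x+\bar\omega)=g^3.\]
Let $\bar n=\nabla d(\bar x+\bar\omega)$ and $m=-\bar\omega\cdot\bar n$. Then $m\le\frac13$, and concavity gives $m\ge d(\bar x)-g^3\ge\ell/2$. Choose $\bar\xi\perp\bar\omega$, with $|\bar\xi|\le2(|\bar v|+1)$, such that
\begin{equation}\label{inout}
(\bar v+\bar\xi)\cdot\bar n=-\frac m2,\qquad\text{and hence}\qquad(\bar v+\bar\xi-\bar\omega)\cdot\bar n=\frac m2.
\end{equation}

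\textbf{Step 2.} We show that a collision with an auxiliary sphere does not change $F$. Fix a point $\bar z$ of the path and consider parameters
\[S\in\cS\cup\cS^\tau,\qquad z=(x,v)\in\BB(\bar z,3a),\qquad\kappa\in\BB(\bar\omega,2a),\qquad s\in(0,a].\]
Let $\omega=\kappa/|\kappa|$, and let $\xi\in\omega^\perp$ be within $a$ of the projection of $\bar\xi$ on $\omega^\perp$. The sphere $p=(x+\omega,v+\xi-\kappa)$ touches $z$. Their collision changes $z$ into $z'=(x,v-\kappa)$ and gives $p$ the velocity $v+\xi$. All these speeds are at most $V_*$. Set
\[\Sigma=(S+z+p)^{-s}.\]
The map $(S,z,\kappa,\xi,s)\mapsto\Sigma$ is injective, since $s$ is the collision time of the marked pair. Its Jacobian with respect to $\mm$ is $|\kappa|^{2-n}$, which is close to $1$. Here we use that free flight over short times preserves $\mu$ on loose configurations.

Between the times $-h$ and $h$, every sphere moves by $O(hV_*)=o(\ell)$. By (a), (c) and $|\bar\omega-\ee|\le\frac15$, the collision of $z$ and $p$ is the only one, and no sphere other than $p$ can reach the wall. The sphere $p$ is inside the vessel between times $0$ and $s$, because $aV_*=o(g^3)$. We claim that, outside a negligible set of parameters,
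\begin{equation}\label{partner}
F(\Phi_{-h}\Sigma)=F\big((S+z)^{-h-s}\big),\qquad F(\Phi_h\Sigma)=F\big((S+z')^{h-s}\big).
\end{equation}

Suppose that $k=1$. The velocities of $p$ are within $CaV_*=o(m)$ of those in (\ref{inout}). By the concavity of $d$, the sphere $p$ reaches the wall in both time directions within a time $Cg^3/\ell=o(h)$. The states compared in (\ref{partner}) are then equal.

Suppose that $k\ge2$. The states compared in (\ref{partner}) differ by the presence of $p$, and we check that the corresponding pairs are in $\cA_{k-1}$. At the times $\pm h$, the gap between the marked spheres is at least $h/2\ge g_{k-1}$, the other margins are at least $g/2$, and the speeds are at most $V_k+3$. This gives (a). Condition (b) follows from (\ref{depth}). The segment of length $4(k-1)$ issued from $p$ stays within $o(g)$ of $x^0+[1,4k]\ee$, which gives (c) with respect to the spheres of $S$. If $y$ is the vector from the centre of the other marked sphere to that of $p$, then $y\cdot\ee>0$, so $|y+s'\ee|^2\ge|y|^2+s'^2$ for $s'\ge0$. This gives the rest of (c). Since $\Phi_{\pm h}$ preserves $\mm$ on the states considered, (\ref{partner}) follows from the definition of $\epsilon_{k-1}$.

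We now apply (\ref{flow}) to $\Sigma$ with the times $\pm h$, and to $S+z$ and $S+z'$ for each fixed $(\kappa,\xi,s)$. With (\ref{partner}), this shows that $F(S+z)$ and $F(S+z')$ both equal $F(\Sigma)$ outside a negligible set. The range of $(\xi,s)$ has measure at least $1/\Gamma$. Therefore
\begin{equation}\label{kick}
F\big(S+(x,v)\big)=F\big(S+(x,v-\kappa)\big)\quad\text{outside a negligible set of }(S,z,\kappa).
\end{equation}

\textbf{Step 3.} We deduce that small displacements of $z$ do not change $F$. Fix $b\in\RR^n$ with $|b|\le a$. Apply (\ref{kick}) to $(v,\kappa)$ and to $(v+b,\kappa+b)$, and average over $\kappa\in\BB(\bar\omega,a)$. We obtain
\[F\big(S+(x,v)\big)=F\big(S+(x,v+b)\big)\]
outside a negligible subset of $(\cS\cup\cS^\tau)\times\BB(\bar z,2a)$. Combining this with (\ref{flow}), we have, outside a negligible subset of $\cS\times\BB(\bar z,a)$,
\begin{align*}
F\big(S+(x,v)\big)&=F\big(S^\tau+(x+\tau v,v)\big)=F\big(S^\tau+(x+\tau v,v+b)\big)\\
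&=F\big(S+(x-\tau b,v+b)\big)=F\big(S+(x-\tau b,v)\big).
\end{align*}

\textbf{Step 4.} The path is covered by $\Gamma$ such displacements. Let $z^1$ be its end point and $\tilde z=z+(z^1-z^0)$, the sum being taken in $\RR^{2n}$. Then $F(S+z)=F(S+\tilde z)$ outside a negligible subset of $\cS\times\BB(z^0,a)$.

If $k\ge2$ and $(S,z)\in\cA_k$, then $(S,\tilde z)\in\cA_{k-1}$, because $d$ has decreased by $\frac3{100}+o(1)>\frac1{40}$. If $k=1$, the sphere $\tilde z$ is absorbed before time $2\ell$, and nothing else happens meanwhile since $\ell V_*=o(g)$. Hence $\Phi_{2\ell}(S+\tilde z)=\Phi_{2\ell}S$, and (\ref{flow}) applies. In both cases $F(S+\tilde z)=F(S)$ outside a negligible set.
\end{proof}

\subsection{Proof of Proposition \ref{erase}}

\textbf{Step 1.} We control the spheres that prevent a given one from sliding out. Choose $CL^{n-1}$ points $x_*\in\partial\Lambda$ such that the balls $\BB(x_*,r+1)$ cover $\Lambda\setminus\Lambda_r$, and fix one of them. For centres $y,y'$ in $\BB(x_*,L^{1/3})$, say that $y'$ \emph{obstructs} $y$ if
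\[y'-y=s\ee+b,\qquad s>0,\quad b\perp\ee,\quad|b|\le2.\]
Consider a chain $y_0,\dots,y_j$ with $y_0\in\BB(x_*,r+1)$ and $j\le r$, in which each centre obstructs the previous one. By convexity,
\[0\le d(y_j)\le(y_j-x_*)\cdot n_*\le r+1+2j-\frac1{20}\sum_is_i.\]
So $\sum s_i\le62r$, $d(y_j)\le3r+1$ and $y_j\in\BB(x_*,70r)$. The expected number of chains with $r$ steps is at most
\[Cr^n(4\pi\rho)^r\frac{(62r)^r}{r!}\le Cr^n\rho^{r/2}\]
if $\rho_0$ is a small enough absolute constant. Let $E$ be the event that $X$ is $(g_{k_0},V_{k_0})$-loose and that no $x_*$ has a chain with $r$ steps. By (\ref{gnz}) and (\ref{defr}), $\PP(E^c)\le CL^{n-B}$.

\medskip
\textbf{Step 2.} Suppose that $E$ holds and that $F(S)\ne F(S-z)$ for some $z\in X\cap\BB(x_*,r+1)$. Let $\mathcal C$ consist of $z$ and of the spheres reached by chains from $z$. Remove the spheres of $\mathcal C$ one at a time, in decreasing order of $y\cdot\ee$, once starting from $X$ and once starting from $X-z$. Both sequences end at $X\setminus\mathcal C$. Hence one of the removals changes $F$.

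The sphere $z'$ removed at that stage, of centre $y$, is no longer obstructed. Every remaining centre $y'\in\BB(x_*,L^{1/3})$ either is at distance more than $2$ from the line $y+\RR\ee$, or satisfies $(y'-y)\cdot\ee\le0$. In the second case $|y+s\ee-y'|^2\ge(1+g_{k_0})^2+s^2$ for $s\ge0$. Thus (c) holds, and (a) and (b) follow from Step 1.

We have found $z'\in X$ and a subset $Q$ of $(X-z')\cap\BB(x_*,70r)$ such that $(S-Q-z',z')\in\cA_{k_0}$ and $F(S-Q)\ne F(S-Q-z')$. By (\ref{gnz}), the expected number of such $(Q,z')$ is at most
\[\exp\big(\rho\,|\BB(x_*,70r)|\big)\,\epsilon_{k_0}\le L^{Cr^2}\delta,\]
where we used Lemma \ref{slide} and $r^n\le Cr^2\ln L$. We sum over $x_*$ and recall that there are at most $CL^n$ spheres. This gives
\[I:=\EE\sum_{z\in X,\ d(x)\le r}\mathbf 1_{\{F(S)\ne F(S-z)\}}\le L^{Cr^2}\delta+CL^{2n-B}.\]

\textbf{Step 3.} Given $X\cap\Lambda_r$, the other spheres follow the Gibbs measure of the region left available to them. By Lemma \ref{static}, $\EE\Var(F\,|\,t,X\cap\Lambda_r)\le2I$. Let $G$ be the more likely value of $F$ given $(t,X\cap\Lambda_r)$. Then $\PP(F\ne G)\le4I$. \qed

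\section{From the vessel to the periodic gas}\label{S3}

From now on, $Y$ has the Gibbs law of activity $\rho$ on the torus $(\RR/R\ZZ)^n$, with $R\ge10L$, and $\Phi_s$ is the hard-sphere flow on this torus. We regard $\Lambda\subset U$ as subsets of the torus. Galilean invariance reads
\begin{equation}\label{galileo}
\Phi_s(Y\oplus u)=\text{the translate by }su\text{ of }(\Phi_sY)\oplus u.
\end{equation}
In particular, the law of $Y\oplus u$ is invariant under the flow.

\begin{lemma}\label{transfer}
Let $r$ be given by (\ref{defr}), and let the observable $G$ depend only on $t$ and on the spheres in $\Lambda_r$. Let $|u|\le L^{-n/2}$ and $0<s\le R^{-4n}$, and let $T$ and $1/s$ be positive integers. Then
\[\PP\big(G(t+T,\Phi_T(Y\oplus u))\ne G(t,Y\oplus u)\big)\le CT\Big(\frac{(\delta(G)+L^{n-B})^{1/2}}s+L^ns^{1/2}\Big).\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} During a time $s$, all speeds stay below $s^{-1/4}$ except with probability at most $s^4$, both in the vessel and in the torus. In the torus, this holds because the energy $\mathcal E$ of $Y\oplus u$ satisfies $\EE e^{c\mathcal E}\le e^{CR^n}$ for some $c>0$, while $s^{-1/2}\ge R^{2n}$. In the vessel, let $\mathcal E$ be the initial energy plus the energy of all the velocities drawn at the wall before time $1$. The same bound holds for small $c=c(c_0)$, since the number of visits of each sphere to the wall is dominated by a geometric variable.

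Call a configuration $X'$ in $\Lambda_{r-5}$ \emph{sparse} if none of its centres has two others within distance $1+2s^{3/4}$. Suppose that the initial configuration has a sparse restriction $X'$ to $\Lambda_{r-5}$ and that the speed bound holds. A sphere that is in $\Lambda_r$ at time $s$ started in $\Lambda_{r-1}$. It has at most one possible collision partner, which itself has no other one. So the configuration in $\Lambda_r$ at time $s$ is a function $\Psi(X')$, obtained by letting single spheres and pairs evolve in isolation. This function is the same in the vessel and in the torus.

\medskip
\textbf{Step 2.} Let $E$ be the set of $(t,X')$ such that $X'$ is sparse and $G(t+s,\Psi(X'))\ne G(t,X')$. In the vessel, $\PP(E)\le\delta(G)+s^4$. By Lemma \ref{static} and (\ref{defr}),
\begin{equation}\label{marg}
\text{the laws of }X\cap\Lambda_{r-5}\text{ and }Y\cap\Lambda_{r-5}\text{ are within }CL^{n-B}.
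\end{equation}
By (\ref{boost}), the probability of $E$ for $Y\oplus u$ is at most $C(\delta(G)+L^{n-B}+s^4)^{1/2}$. By (\ref{gnz}), sparseness fails with probability at most $CL^ns^{3/2}$. So the probability that $G$ changes over one step of length $s$ is at most
\[C(\delta(G)+L^{n-B})^{1/2}+CL^ns^{3/2}.\]
We sum over the $T/s$ steps, using the stationarity of $Y\oplus u$.
\end{proof}

\section{Almost conserved local observables}\label{S4}

This section concerns only the isolated gas, and all its bounds are polynomial in $L$. By Lemma \ref{static}, the law of $Y\cap U$ depends on $R\ge10L$ only up to an error $CL^n2^{-L}$.

\begin{prop}\label{core}
For every $A\ge1$ there is $J\ge n$ such that the following holds for $L$ large. Let the observable $G$ depend only on $t$ and on the spheres in $U$. Assume that
\begin{equation}\label{cons}
\PP\big(G(t+T,\Phi_T(Y\oplus u))\ne G(t,Y\oplus u)\big)\le L^{-J}
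\end{equation}
for all $R\in[10L,L^J]$, all positive integers $T\le L^J$ and all $|u|\le L^{-n/2}$. Then, on each of these tori, $\int\Var G(t,Y)\,dt\le4L^{-A}$.
\end{prop}

We extend $G$ measurably to finite sets with overlaps. Set $\epsilon=L^{-A}$ and $T_*=\lceil4L^{1+n/2}\epsilon^{-2}\rceil$. To an integer $K$ we associate
\begin{equation}\label{family}
R=10KL,\qquad T=KT_*,\qquad u_k=\frac{4kL}T\ee_1,\qquad U_k=U-4kL\ee_1\qquad(1\le k\le K),
\end{equation}
where $\ee_1$ is the first basis vector. Then $|u_k|\le\epsilon^2L^{-n/2}$, and the cubes $U_k$ are at mutual distances at least $2L$. For a given $t$, set
\[G_k=G(t,Y\oplus u_k),\qquad G_k^*=G(t+T,\Phi_T(Y\oplus u_k)).\]
The bit $G_k$ is a function of $Y\cap U$. By (\ref{galileo}), $G_k^*$ is a function of $(\Phi_TY)\cap U_k$. We use this construction with two values of $K$.

\subsection{A smoothing property}

In this subsection $K=K_1:=\lceil L^n\epsilon^{-2}\rceil$. We label the spheres at random and use the Euclidean norm on their coordinates, of which there are at most $CR^n$.

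\begin{lemma}\label{regular}
There are a number $W\in[R^{2n},L^C]$, with $C=C(A)$, and an event of probability at least $1-\epsilon^2$ on which the following holds on the ball of radius $e^{-W}$ around $Y$.
\begin{enumerate}[(1)]
\item The map $\Phi_T$ is smooth, and $D\Phi_T$, $(D\Phi_T)^{-1}$ and $D^2\Phi_T$ have norm at most $e^W$.
\item The labels of the spheres in $U$ at time $0$, and in each $U_k$ at time $T$, do not vary.
\item The Gibbs density varies by a factor $1+O(We^{-W})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1/b$ be a large integer. The gap of a pair is the distance between its centres minus $1$. Call a pair close if its gap is at most $5b^{7/8}$. We require that the total energy be at most $\frac12b^{-1/4}$, and that at each time of $b\ZZ\cap[0,T]$:
\begin{itemize}
\item all gaps are at least $b^2$, and at most one pair is close;
\item the normal relative velocity of a close pair is at least $b^{1/4}$ in absolute value.
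\end{itemize}
We also require that no centre be within $b$ of $\partial U$ at time $0$, or of some $\partial U_k$ at time $T$. By stationarity and (\ref{gnz}), these conditions fail with probability at most
\[CR^nb^{1/4}+C\frac Tb\big(R^nb^2+R^{2n}b^{7/4}+R^nb^{9/8}\big)\le CTR^{2n}b^{1/8}.\]
This is at most $\epsilon^2$ for a choice of $1/b$ in $[R^{2n},L^C]$.

Under these conditions the speeds are at most $b^{-1/8}$. In a step of length $b$, only the close pair can collide, and free flight changes its normal relative velocity by $O(b^{3/4})$. On the ball of radius $b^3$ around the current point, $\Phi_b$ is therefore either free flight throughout, or given throughout by one transversal collision. By the explicit formulas, $D\Phi_b$, its inverse and $D^2\Phi_b$ are bounded there by $b^{-C}$. Composing the $T/b$ steps gives (1) and (2) with $W=C(T/b)\ln(1/b)$. Property (3) follows from the bounds on the gaps and on the energy.
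\end{proof}

For a mesh $\gamma$, let $\widehat Y$ be obtained from $Y\cap U$ by moving each sphere, independently, to a uniform point of its cell in the grid $\gamma\ZZ^{2n}$.

\begin{lemma}\label{smooth}
There is $k\le K_1$ such that, for all $\gamma\le e^{-8W}$, the laws of
\[\big(Y\cap U,\ (\Phi_TY)\cap U_k\big)\qquad\text{and}\qquad\big(\widehat Y,\ (\Phi_TY)\cap U_k\big)\]
are within $C\epsilon^2$ of each other.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that, for most $k$, the two components can be varied independently. Let $Y$ be in the event of Lemma \ref{regular} and let $\mathsf J=D\Phi_T(Y)$. Let $\Pi$ select the coordinates of the spheres in $U$ at time $0$, and $\Pi_k$ those of the spheres in $U_k$ at time $T$. The rank $p$ of $\Pi$ is at most $CL^n$. Let $\mathsf P$ be the orthogonal projection on the range of $(\Pi\mathsf J^{-1})^{\top}$. The $\Pi_k$ are mutually orthogonal projections, so
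\[\sum_k\tr(\Pi_k\mathsf P)\le\tr\mathsf P=p.\]
Hence $\|\Pi_k\mathsf P\|^2\le\tr(\Pi_k\mathsf P)\le\frac14$ for all but $4p$ values of $k$. By averaging, there is a deterministic $k$ such that this inequality and Lemma \ref{regular} both hold with probability at least $1-C\epsilon^2$. We call such a $Y$ good.

For good $Y$, let $\mathsf L=(\Pi,\Pi_k\mathsf J)$ be the differential at $Y$ of $\Theta=(\Pi,\Pi_k\Phi_T)$. For $y_1$ in the range of $\Pi$ and $y_2$ in the range of $\Pi_k$, the vectors $(\Pi\mathsf J^{-1})^\top y_1$ and $y_2$ make an angle whose cosine is at most $\frac12$ in absolute value. Therefore
\begin{equation}\label{sub}
|\mathsf L^\top(y_1,y_2)|\ge e^{-W}\big|(\Pi\mathsf J^{-1})^\top y_1+y_2\big|\ge\tfrac12e^{-2W}|(y_1,y_2)|.
\end{equation}
In particular, $\mathsf L$ has a right inverse $\mathsf L^+$ of norm at most $2e^{2W}$.

\medskip
\textbf{Step 2.} Let $Y'=Y+\sigma\eta$, where $\sigma=e^{-5W}$ and $\eta$ is a standard Gaussian vector of the same dimension as $Y$. This dimension is at most $C\sqrt W$, so $|\eta|\le W$ except with probability at most $e^{-W}$. For good $Y$ and $|\eta|\le W$, write
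\[\Theta(Y')=\Theta(Y)+\sigma\mathsf L\big(\eta+\varphi(\eta)\big),\qquad\varphi(\eta)=\sigma^{-1}\mathsf L^+\big(\Theta(Y')-\Theta(Y)-\sigma\mathsf L\eta\big).\]
Taylor's formula gives $|\varphi|+\|D\varphi\|\le CW^2e^{3W}\sigma\le e^{-W}$. The map $\eta\mapsto\eta+\varphi(\eta)$ is thus injective on $\{|\eta|\le W\}$, and changes volumes and the Gaussian density by factors $1+O(We^{-W})$. Given a good $Y$, the law of $\Theta(Y')$ is therefore within $\epsilon^2$ of a Gaussian law. By (\ref{sub}), the covariance of this Gaussian law is at least $\frac14e^{-14W}$ times the identity.

Its density $f$ satisfies $\|\partial_if\|_{L^1}\le2e^{7W}$ for each $i$. Averaging $f$ over cells of mesh $\gamma$ in the first $p$ variables changes it in $L^1$ by at most $2p\gamma e^{7W}\le\epsilon^2$. Using (2) of Lemma \ref{regular} and averaging over $Y$, we obtain the statement with $Y'$ in place of $Y$. By (3) of Lemma \ref{regular}, the laws of $Y'$ and $Y$ are within $2\epsilon^2$, which concludes the proof.
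\end{proof}

\subsection{Proof of Proposition \ref{core}}

\textbf{Step 1.} We fix the parameters. For $\gamma\in[\frac12e^{-8W},e^{-8W}]$, the variable $Z_\gamma(Y\cap U)$ takes at most $e^{W'}$ values on the event that all speeds in $U$ are at most $L$, where $W'=CL^nW$. This event has probability $1-o(1)$.

Let $K_2$ be the smallest multiple of $K_1$ that exceeds $16W'/\epsilon$. Choose $\gamma$ in the above interval so that $4L/(K_2T_*)$ is an integer multiple of $\gamma$. The velocities $u_k$ in (\ref{family}) then belong to $\gamma\ZZ^n$, both for $K=K_1$ and for $K=K_2$.

In both families, $K$, $R$ and $T$ are bounded by a power of $L$ depending only on $A$. Choose $J\ge n$ so large that (\ref{cons}) applies to both families and that $(K_1+K_2)L^{-J}\le\epsilon^3$. By Markov's inequality, for all $t$ outside a set of measure $\epsilon$,
\begin{equation}\label{goodt}
\PP(G_k\ne G_k^*)\le\epsilon^2\qquad\text{for every }k\text{ in both families.}
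\end{equation}
We fix such a $t$.

\medskip
\textbf{Step 2.} We use the first family to show that $G$ depends on few digits. Let $k$ be given by Lemma \ref{smooth}. That lemma and (\ref{goodt}) give $\PP(G(t,\widehat Y\oplus u_k)\ne G_k^*)\le C\epsilon^2$, and hence
\[\PP\big(G(t,\widehat Y\oplus u_k)\ne G(t,Y\oplus u_k)\big)\le C\epsilon^2.\]
Since $u_k\in\gamma\ZZ^n$, the resampling commutes with the addition of $u_k$. By (\ref{boost}), we get $\PP(G(t,\widehat Y)\ne G(t,Y))\le C\epsilon^2$. Now $\widehat Y$ is a function of $Z_\gamma(Y\cap U)$ and of independent random variables. Freezing the latter, we find a function $\widetilde G$ such that
\begin{equation}\label{digits}
\PP\big(G(t,Y)\ne\widetilde G(Z_\gamma(Y\cap U))\big)\le C\epsilon^2.
\end{equation}
This inequality involves only the law of $Y\cap U$. It therefore also holds on the torus of the second family.

\medskip
\textbf{Step 3.} We use the second family to show that $G$ is almost constant. Consider the word
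\[w=\Big(\widetilde G\big(Z_\gamma((Y\oplus u_k)\cap U)\big)\Big)_{k\le K_2}.\]
It is a function of $Z_\gamma(Y\cap U)$. By (\ref{boost}), (\ref{goodt}) and (\ref{digits}), $\PP(w_k\ne G_k^*)\le C\epsilon^2$ for each $k$. By Markov's inequality, with probability $1-o(1)$, the word $(G_k^*)_{k\le K_2}$ is within Hamming distance $\epsilon K_2/2$ of a deterministic list of at most $e^{W'}$ words.

On the other hand, $\Phi_TY$ has the Gibbs law. Applying Lemma \ref{static} to $U_k$ conditionally on the spheres in $U_1,\dots,U_{k-1}$, we see that the law of $(G_k^*)_{k\le K_2}$ is within $CK_2L^n2^{-L}=o(1)$ of the product of its marginals.

Suppose that $p_t:=\PP(G(t,Y)=1)$ belongs to $[2\epsilon,1-2\epsilon]$. By (\ref{boost}) and (\ref{goodt}), each $G_k^*$ takes each of its two values with probability at least $\epsilon$. For independent bits with this property, Chernoff's inequality bounds by $e^{-\epsilon K_2/8}$ the probability of being within $\epsilon K_2/2$ of a given word. We obtain
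\[1-o(1)\le e^{W'}e^{-\epsilon K_2/8}\le e^{-W'},\]
which is impossible. Hence $\Var G(t,Y)\le2\epsilon$ on the second torus, for all $t$ outside a set of measure $\epsilon$. Changing the torus costs at most $CL^n2^{-L}$, and the result follows. \qed

\section{Proof of Theorem \ref{main}, Corollary \ref{cor} and Theorem \ref{fill}}\label{S5}

\subsection{Proof of Proposition \ref{key}}

Let $J\ge A+1$ be given by Proposition \ref{core} for the exponent $A+1$, and take $B=50J$. Since $r\le Cq$, Proposition \ref{erase} shows that if $\delta(F)\le L^{-Cq^2}$ with $C$ large enough, then
\[\PP(F\ne G)\le CL^{2n-B},\qquad\delta(G)\le\delta(F)+2\PP(F\ne G)\le CL^{2n-B}.\]
Apply Lemma \ref{transfer} with $1/s=\lceil L^{20J}\rceil$. For $R,T\le L^J$, its right-hand side is at most $C(L^{n-4J}+L^{n-9J})\le L^{-J}$. So (\ref{cons}) holds, and $\int\Var G(t,Y)\,dt\le4L^{-A-1}$. By (\ref{marg}),
\[\int\Var_\mu F(t,\cdot)\,dt\le4L^{-A-1}+CL^{2n-B}\le L^{-A}.\]
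This proves the proposition. \qed

\subsection{Proof of Theorem \ref{main}}

\textbf{Step 1.} We show that the conditional law of $\theta$ varies slowly. Draw $\theta$ with law $\pi$, then $X_0$ with law $\mu^\theta$, and run the process. After averaging over $\theta$, this is the stationary process. Let $f_t^\theta$ be a jointly measurable version of the density of $\mu^\theta P_t$ with respect to $\mu$. The law of $\theta$ given $X_t=X$ is
\[\pi_{t,X}(d\theta)=f_t^\theta(X)\,\pi(d\theta).\]
The quantity $I(t)=\EE\ln f_t^\theta(X_t)$ is non-negative, and $I(0)=H$. By the Markov property, $\pi_{t,X_t}$ is also the law of $\theta$ given $(X_t,X_{t+s})$. Hence
\[\EE\,\Ent(\pi_{t,X_t}\,|\,\pi_{t+s,X_{t+s}})=I(t)-I(t+s).\]
Let $t_0\ge2$ and identify $[0,t_0)$ with the circle $\RR/t_0\ZZ$. The Lebesgue integral of the right-hand side over $[0,t_0-s]$ is at most $sH$. Pinsker's and Jensen's inequalities give, for $0\le s\le2$ and the uniform probability $dt$ on the circle,
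\begin{equation}\label{slow}
\int\EE\|\pi_{t,X_0}-\pi_{t+s,X_s}\|\,dt\le\sqrt{H/t_0}+2/t_0.
\end{equation}
The last term accounts for the times at which the clock wraps around.

\medskip
\textbf{Step 2.} We turn $\pi_{t,X}$ into a random observable by correlated sampling. Take an independent Poisson process of points $(\theta,y,y')$, with $y,y'>0$, of intensity $\pi(d\theta)\,dy\,dy'$. Attach an independent fair bit to each point. Let $F(t,X)$ be the bit of the point with smallest $y'$ among those with $y<f_t^\theta(X)$.

Consider two states whose conditional laws have densities $f,f'$ and are at distance $\Delta$. They select the same point with probability
\[\frac{\int\min(f,f')\,d\pi}{\int\max(f,f')\,d\pi}=\frac{1-\Delta}{1+\Delta}.\]
So their values of $F$ differ with probability $\Delta/(1+\Delta)\in[\Delta/2,\Delta]$.

By stationarity, $\delta_s(F)\le\delta_{s'}(F)+\delta_{s+s'}(F)$. Averaging over $s'\in[0,1]$ gives $\delta(F)\le2\int_0^2\delta_s(F)\,ds$. By (\ref{slow}),
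\[\EE\,\delta(F)\le4\big(\sqrt{H/t_0}+2/t_0\big).\]
Proposition \ref{key} with the exponent $A+1$ and Markov's inequality then give
\begin{equation}\label{upper}
\EE\int\Var_\mu F(t,\cdot)\,dt\le L^{-A-1}+4L^{Cq^2}\big(\sqrt{H/t_0}+2/t_0\big).
\end{equation}

\textbf{Step 3.} Let $X,X'$ be independent with law $\mu$. For $t\in[0,t_0)$, Step 2 and convexity give
\[4\,\EE\Var_\mu F(t,\cdot)\ge\EE\|\pi_{t,X}-\pi_{t,X'}\|\ge\EE\|\pi_{t,X}-\pi\|=\int\|\mu^\theta P_t-\mu\|\,\pi(d\theta).\]
The right-hand side is non-increasing in $t$. Its value at $t_0$ is therefore at most four times the right-hand side of (\ref{upper}). This is at most $L^{-A}$ as soon as $t_0\ge(1+H)L^{C'q^2}$, with $C'$ large enough. \qed

\subsection{Proof of Corollary \ref{cor} and Theorem \ref{fill}}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), write $\mu=L^{-A}\mu'+(1-L^{-A})\mu''$. This decomposition has $H\le\ln2$, and we apply Theorem \ref{main} with the exponent $2A$.

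For (2), use the decomposition $\mu=\varphi\mu+(1-\varphi)\mu$, with both terms normalized. The covariance is bounded in absolute value by the contribution of the first term to the integral in Theorem \ref{main}.

For (3), take $\theta=Z_\gamma(X_0)$. There are at most $CL^n$ spheres and their velocities are Gaussian, so $H\le CL^n\ln(L/\gamma)$. We conclude by Theorem \ref{main} with the exponent $2A$ and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fill}]
Let $\mu_j$ be the Gibbs measure of activity $\min(\rho,L^{-n}(1+L^{-n})^j)$, for $j\ge0$. We have $\mu_j=\mu$ after at most $CL^n\ln L$ stages. The empty configuration has $\mu_0$-probability at least $e^{-2^n}$. Since there are at most $CL^n$ spheres,
\[\mu_j\le(1+L^{-n})^{CL^n}\mu_{j+1}\le C\mu_{j+1}.\]
The quantity $q$ increases with the activity. We may therefore apply (1) of Corollary \ref{cor} at each stage, with the exponent $A+n+1$ and a common duration $L^{Cq^2}$. Markov kernels contract the total variation distance, so the final error is at most the sum of the errors of the stages, which is less than $L^{-A}$.
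\end{proof}

\begin{thebibliography}{BGSS23}

\bibitem[AD21]{AD} D.~Ampelogiannis and B.~Doyon. Long-time dynamics in quantum spin lattices: ergodicity and hydrodynamic projections at all frequencies and wavelengths. arXiv:2112.12747.

\bibitem[AG11]{AG} K.~Aoki and F.~Golse. On the speed of approach to equilibrium for a collisionless gas. \emph{Kinet. Relat. Models} 4, 2011.

\bibitem[Ale75]{Alexander} R.~K. Alexander. \emph{The infinite hard-sphere system}. PhD thesis, University of California, Berkeley, 1975.

\bibitem[AS19]{AS} O.~Angel and Y.~Spinka. Pairwise optimal coupling of multiple random variables. arXiv:1903.00632.

\bibitem[Ber20]{Bernou} A.~Bernou. A semigroup approach to the convergence rate of a collisionless gas. \emph{Kinet. Relat. Models} 13, 2020.

\bibitem[BF22]{BF} A.~Bernou and N.~Fournier. A coupling approach for the convergence to equilibrium for a collisionless gas. \emph{Ann. Appl. Probab.} 32, 2022.

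\bibitem[BGSS23]{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella. Long-time correlations for a hard-sphere gas at equilibrium. \emph{Comm. Pure Appl. Math.} 76, 2023.

\bibitem[Bro97]{Broder} A.~Broder. On the resemblance and containment of documents. In \emph{Compression and Complexity of Sequences}, 1997.

\bibitem[DHM24]{DHM} Y.~Deng, Z.~Hani and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818.

\bibitem[DV05]{DV} L.~Desvillettes and C.~Villani. On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation. \emph{Invent. Math.} 159, 2005.

\bibitem[GKI85]{GKI} S.~Goldstein, C.~Kipnis and N.~Ianiro. Stationary states for a mechanical system with stochastic boundary conditions. \emph{J. Stat. Phys.} 41, 1985.

\bibitem[GLP81]{GLP} S.~Goldstein, J.~L. Lebowitz and E.~Presutti. Mechanical systems with stochastic boundaries. In \emph{Random Fields (Esztergom, 1979)}, Colloq. Math. Soc. J\'anos Bolyai 27, 1981.

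\bibitem[GLR86]{GLR} S.~Goldstein, J.~L. Lebowitz and K.~Ravishankar. Approach to equilibrium in models of a system in contact with a heat bath. \emph{J. Stat. Phys.} 43, 1986.

\bibitem[Guo10]{Guo} Y.~Guo. Decay and continuity of the Boltzmann equation in bounded domains. \emph{Arch. Ration. Mech. Anal.} 197, 2010.

\bibitem[HPP20]{HPP} T.~Helmuth, W.~Perkins and S.~Petti. Correlation decay for hard spheres via Markov chains. arXiv:2001.05323.

\bibitem[KL05]{KL} Yu.~Kondratiev and E.~Lytvynov. Glauber dynamics of continuous particle systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41, 2005.

\bibitem[KLT13]{KLT} H.-W. Kuo, T.-P. Liu and L.-C. Tsai. Free molecular flow with boundary effect. \emph{Comm. Math. Phys.} 318, 2013.

\bibitem[Lan75]{Lanford} O.~E. Lanford. Time evolution of large classical systems. In \emph{Lecture Notes in Physics} 38, Springer, 1975.

\bibitem[Lu26]{Lu} J.~Lu. Log-Sobolev inequalities for boundary-driven anharmonic chains. arXiv:2607.13953.

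\bibitem[Men20]{Menegaki} A.~Menegaki. Quantitative rates of convergence to non-equilibrium steady state for a weakly anharmonic chain of oscillators. \emph{J. Stat. Phys.} 181, 2020.

\bibitem[Sim13]{Simanyi} N.~Sim\'anyi. Singularities and non-hyperbolic manifolds do not coincide. \emph{Nonlinearity} 26, 2013.

\bibitem[Son07]{Sone} Y.~Sone. \emph{Molecular Gas Dynamics}. Birkh\"auser, 2007.

\bibitem[VS71]{VS} K.~L. Volkovysskii and Ya.~G. Sinai. Ergodic properties of an ideal gas with an infinite number of degrees of freedom. \emph{Funct. Anal. Appl.} 5, 1971.

\bibitem[Yar13]{Yarmola} T.~Yarmola. Sub-exponential mixing of open systems with particle-disk interactions. arXiv:1302.6083.

\end{thebibliography}
\end{document}
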